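\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\title[Long time stability of gravity waves]{Long time stability of periodic gravity water waves on generic flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Gravity water waves, long time stability, small divisors, modified energy.}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\nn}[1]{|||#1|||}

\begin{document}

\begin{abstract}
In this paper, we show that on almost every flat torus of dimension $d\geq 2$, every solution of the deep gravity water wave equations which is initially of size $\varepsilon$ in a high Sobolev norm remains of size $\varepsilon$, in the same norm, for times of order $\varepsilon^{-3}$.
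\end{abstract}
\maketitle

\section{Introduction}

In this paper, we study the lifespan of small solutions of the gravity water wave equations
\begin{equation}\label{ww}
\left\{
\begin{aligned}
\partial_t\eta&=G(\eta)\psi,\\
\partial_t\psi&=-\eta-\frac12|\nabla\psi|^2+\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}
\end{aligned}
\right.
\end{equation}
on the flat torus $\T_\Gamma=\R^d/2\pi A^{-T}\Z^d$, $A\in GL(d,\R)$, whose lattice of frequencies is $\Gamma=A\Z^d$. The fluid is infinitely deep and occupies $\{y<\eta(t,x)\}$. The function $\psi$ is the trace of the harmonic velocity potential $\phi$, and $G(\eta)\psi=(\partial_y\phi-\nabla\eta\cdot\nabla_x\phi)|_{y=\eta}$. The physical, three dimensional fluid corresponds to $d=2$. The mean of $\eta$ is conserved and we take it to be zero. The function $\psi$ is understood modulo constants and is identified with its representative of zero mean. The vertical and horizontal velocities at the surface are
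\begin{equation*}
B=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V=\nabla\psi-B\nabla\eta.
\end{equation*}
As in the Cauchy theory of Alazard, Burq and Zuily \cite{ABZ}, we measure solutions by
\begin{equation*}
\nn{(\eta,\psi)}_s=\|\eta\|_{H^s}+\|\psi\|_{H^s}+\|V\|_{H^{s-1/2}}+\|B\|_{H^{s-1/2}}.
\end{equation*}

For data of size $\varepsilon$, the local theory gives a lifespan of order $\varepsilon^{-1}$. When $x\in\R^2$, dispersion leads to global solutions; see \cite{GMS,Wu11,Zh,IPT}. On a torus the waves do not decay, and longer lifespans depend on the \emph{$n$-wave resonances}
\begin{equation}\label{res}
\xi_1+\cdots+\xi_n=0,\qquad \sigma_1|\xi_1|^{1/2}+\cdots+\sigma_n|\xi_n|^{1/2}=0,
\end{equation}
where $\xi_j\in\Gamma\setminus\{0\}$ and $\sigma_j=\pm$. There is no resonance with $n=3$, which accounts for the lifespan $\varepsilon^{-2}$. For $d=1$ see \cite{Wu09,AD,IP15,HIT}.

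For $n=4$ and $d=1$, the system \eqref{res} has non-trivial solutions, the Benjamin-Feir resonances. Dyachenko and Zakharov \cite{DZ} discovered that their coefficients vanish, so that the formal Birkhoff normal form is integrable up to order four; see also Craig and Worfolk \cite{CW}. Berti, Feola and Pusateri \cite{BFP} made this rigorous and obtained the lifespan $\varepsilon^{-3}$ for all small smooth data. Quintic energy estimates were then given by Wu \cite{Wu20} and by Deng, Ionescu and Pusateri \cite{DIP}. Still for $d=1$, longer times are reached in \cite{QF} by excluding some data, and in \cite{BD,BMM} by adding a generic surface tension. We refer to \cite{Be} for a survey.

Much less is known when $d\geq2$. To our knowledge, the best lifespan for general small solutions of \eqref{ww} on a fixed torus is of order $\varepsilon^{-2}$; see Zheng \cite{Zh}, who also tracks the dependence on the period. With a generic surface tension, Ionescu and Pusateri \cite{IP19} obtained $\varepsilon^{-5/3+}$, and Feola, Montalto and Murgante \cite{FMM} recently reached $\varepsilon^{-2}$. Beyond this time scale, the results we know concern special solutions. Quasi-periodic traveling waves in finite depth are constructed in \cite{FMT}, and quintic energy identities for three dimensional waves satisfying a coplanarity condition are derived in \cite{HI}. The obstacle is that in higher dimensions the four-wave small divisors lose derivatives with respect to the \emph{largest} frequency. Such a loss can be tolerated for semilinear equations \cite{BBGI}, but \eqref{ww} is quasilinear.

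Our main result is that the $\varepsilon^{-3}$ stability theorem of \cite{BFP} holds in every dimension, for almost every torus and for \emph{all} small data, with no loss of derivatives. The energy of each Fourier mode is also almost conserved.

\begin{thm}\label{t}
Let $d\geq2$. There are $s_*$ and $\nu_*$, depending only on $d$, such that for Lebesgue almost every $A\in GL(d,\R)$ and every $s\geq s_*$ there exist $\varepsilon_0,c_0,C_0>0$ with the following property. If the real initial datum has zero mean and
\begin{equation*}
\nn{(\eta_0,\psi_0)}_s\leq\varepsilon\leq\varepsilon_0,
\end{equation*}
then the solution of \eqref{ww} on $\T_\Gamma$ exists for $|t|\leq c_0\varepsilon^{-3}$ and
\begin{equation}\label{stab}
\nn{(\eta,\psi)(t)}_s\leq C_0\varepsilon,\quad\forall~|t|\leq c_0\varepsilon^{-3}.
\end{equation}
Moreover, on the same interval the Fourier coefficients of $u=\eta+\ii|D|^{1/2}\psi$ satisfy
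\begin{equation}\label{act}
\sum_{\xi\in\Gamma\setminus\{0\}}|\xi|^{2(s-\nu_*)}\,\big||u_\xi(t)|^2-|u_\xi(0)|^2\big|\leq C_0(\varepsilon^3+\varepsilon^5|t|).
\end{equation}
\end{thm}

We deduce Theorem \ref{t} in section \ref{s2} from a paralinearization with analytic remainder (Theorem \ref{t1}) and a quintic energy inequality (Theorem \ref{t2}). Let us describe the argument.
\begin{enumerate}
\item[i)] On a generic lattice, momentum conservation forces every four-wave resonance to be trivial or collinear. Generic tori play a similar role for the Schr\"odinger equation in \cite{BC}. The trivial resonances are harmless by reversibility, as in \cite{BD,IP19}. The collinear ones are harmless by the theorem of Dyachenko and Zakharov, which we transfer to our variables by a uniqueness argument in the spirit of \cite{BFP}.

\item[ii)] We add a cubic and a quartic form to the Sobolev energy, following the modified energy method (see \cite{HIT}). Terms with three comparable large frequencies are controlled by tame estimates, as in \cite{BG}. For terms with only two large frequencies, we require the coefficient to be a symbol in the large frequency. This is an analogue of the T\"oplitz-Lipschitz property of \cite{EK}, which is combined with tame estimates and momentum conservation in \cite{HSY}. Here it compensates the derivative lost in the quasilinear terms. Since the remainder in the equation is analytic, a formal cancellation up to order four implies a quintic estimate by the Schwarz lemma. No interaction coefficient has to be computed.

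\item[iii)] One family of small divisors is not removed by the choice of the lattice. Two opposite long waves with frequencies $\pm k$ scatter a short wave from $\xi-k$ to $\xi+k$, with the divisor
\begin{equation*}
|\xi+k|^{1/2}-|\xi-k|^{1/2}\approx|\xi|^{-3/2}\,\xi\cdot k.
\end{equation*}
For $d\geq 2$ it vanishes on a hyperplane, which the lattice approaches arbitrarily closely. The key point of the paper is that the coefficient to be divided gains half a derivative, by reversibility, and vanishes on the same hyperplane, by isotropy. Hence the quotient is a symbol of exactly the admissible order. To use isotropy, we define all coefficients for arbitrary real frequencies.
\end{enumerate}

Two remarks delimit the result.

\begin{rem}
The condition on $\Gamma$ is given in Definition \ref{nr}. It implies that $|\xi|=|\xi'|$ only for $\xi'=\pm\xi$, and the proof uses this in an essential way. In particular, we make no claim for rectangular tori.
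\end{rem}

\begin{rem}
One dimensional waves are solutions on every $\T_\Gamma$. For them, $\varepsilon^{-3}$ is expected in \emph{\cite{BFP}} to be the optimal stability time for general data, because of the five-wave resonances found in \emph{\cite{CW,DLZ}}. The same is therefore expected of \eqref{stab}, but we do not prove it.
\end{rem}

Section \ref{s2} contains the notation, the two technical theorems and the proof of Theorem \ref{t}. In section \ref{s3}, we paralinearize the equations and describe their Taylor coefficients. In section \ref{s4}, we solve the homological equations and prove the measure estimate. The energy inequality is proved in section \ref{s5}.

\section{Main results}\label{s2}

\subsection{Preliminary}

\subsubsection{Notation}
If $(\eta,\psi)$ solves \eqref{ww}, so does $(\alpha^{-1}\eta,\alpha^{-3/2}\psi)(\alpha^{1/2}t,\alpha x)$ for $\alpha>0$. Thus, except in the measure estimate, we assume that
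\begin{equation*}
|\xi|\geq1\quad\textrm{for all}~\xi\in\Gamma_*:=\Gamma\setminus\{0\}.
\end{equation*}
Functions $f=\sum_{\xi\in\Gamma}f_\xi e^{\ii\xi\cdot x}$ are complex valued unless stated otherwise. We write $\|f\|_r^2=\sum\langle\xi\rangle^{2r}|f_\xi|^2$, and $H^r_0$ is the subspace of $H^r$ where $f_0=0$. Note that $\sum\langle\xi\rangle^r|f_\xi|\lesssim\|f\|_{r+d}$. The dot product is bilinear, and for complex functions $|\nabla\eta|^2$ means $\nabla\eta\cdot\nabla\eta$.

A map is called \emph{analytic} if it is bounded and holomorphic on a ball around the origin of a complex Banach space. The radius may be decreased finitely many times. Radii, implicit constants and constants denoted by $K$ may depend on $\Gamma$ and $s$.

\subsubsection{Paradifferential operators}
Fix a smooth function $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1/8]$ and to $0$ on $[1/4,\infty)$. For a symbol $a(x,\xi)=\sum_{k\in\Gamma}a_k(\xi)e^{\ii k\cdot x}$, $\xi\in\R^d\setminus\{0\}$, set
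\begin{equation*}
T_af=\sum_{\xi\in\Gamma_*,\,k\in\Gamma}\chi\Big(\frac{|k|}{|\xi|}\Big)a_k(\xi)f_\xi e^{\ii(\xi+k)\cdot x},
\end{equation*}
\begin{equation*}
|a|_{m,\rho}=\sum_{k\in\Gamma}\langle k\rangle^\rho\sup_{\xi\neq0}\big(|\xi|^{-m}|a_k(\xi)|+|\xi|^{1-m}|\nabla a_k(\xi)|\big).
\end{equation*}
The function $T_af$ has zero mean, and $|ab|_{m+m',\rho}\lesssim|a|_{m,\rho}|b|_{m',\rho}$ for $\rho\geq0$.

\begin{lem}\label{para}
We have
\begin{equation}\label{p1}
\begin{aligned}
\|T_af\|_{r-m}&\lesssim|a|_{m,0}\|f\|_r,\\
\|(T_aT_b-T_{ab})f\|_{r-m-m'+1}&\lesssim|a|_{m,1}|b|_{m',1}\|f\|_r.
\end{aligned}
\end{equation}
If $a$ and $b$ do not depend on $\xi$, then
\begin{equation}\label{p2}
\|(T_aT_b-T_{ab})f\|_{r+2}\lesssim|a|_{0,2}|b|_{0,2}\|f\|_r.
\end{equation}
If $r\geq d+2$, then
\begin{equation}\label{p3}
\begin{aligned}
\|fg\|_r+\|fg-T_fg-T_gf\|_{r+2}&\lesssim\|f\|_r\|g\|_r,\\
\|fg-T_fg\|_r&\lesssim\|f\|_r\|g\|_d.
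\end{aligned}
\end{equation}
These bounds remain true for Fourier coefficients in Banach spaces and operator valued symbols.
\end{lem}

\noindent\textbf{Proof.}~
All the bounds follow from Young's inequality $\ell^1*\ell^2\subset\ell^2$. For the first one, $|\xi+k|\simeq|\xi|$ on the support of the cutoff. The kernel of $T_aT_b-T_{ab}$ is
\begin{equation*}
\chi\Big(\frac{|k|}{|\xi+l|}\Big)\chi\Big(\frac{|l|}{|\xi|}\Big)a_k(\xi+l)b_l(\xi)-\chi\Big(\frac{|k+l|}{|\xi|}\Big)a_k(\xi)b_l(\xi),
\end{equation*}
and $|\xi+k+l|\simeq|\xi|$ on its support. If $|k|+|l|\leq|\xi|/16$, the three cutoffs equal $1$. We then apply the mean value theorem to $a_k$, and in the case of \eqref{p2} the kernel vanishes. Otherwise we bound the two terms separately and insert a power of $(|k|+|l|)/|\xi|\gtrsim1$. Finally, the product $f_kg_l$ contributes to $fg-T_fg$ only if $|l|\leq8|k|$, and to $fg-T_fg-T_gf$ only if also $|k|\leq8|l|$. This gives \eqref{p3}.
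\qed

\subsubsection{Non-resonant lattices}
An \emph{index} is a pair $J=(\sigma,\xi)\in\{\pm\}\times\Gamma_*$, and $\bar J=(-\sigma,-\xi)$. For $\bJ=(J_1,\ldots,J_n)$ and $I\subset\{1,\ldots,n\}$, we write $\bJ_I=(J_j)_{j\in I}$ and
\begin{equation*}
\Omega(\bJ)=\sum_{j=1}^n\sigma_j|\xi_j|^{1/2},\qquad|\bJ|=\max_j|\xi_j|,\qquad\xi_I=\sum_{j\in I}\xi_j.
\end{equation*}
A quadruple is \emph{trivial} if it is a permutation of $(J,\bar J,J',\bar J')$. It is \emph{collinear} if its four frequencies are parallel.

\begin{defn}\label{nr}
The lattice $\Gamma$ is non-resonant with exponent $\tau$ if the following holds for all quadruples with $\xi_1+\xi_2+\xi_3+\xi_4=0$.
\begin{itemize}
\item If $\Omega(\bJ)=0$, then $\bJ$ is trivial or collinear.
\item If $\Omega(\bJ)\neq0$, then $|\Omega(\bJ)|\gtrsim|\bJ|^{-\tau}$.
\end{itemize}
\end{defn}

Applying this to $((+,\xi),(+,-\xi),(-,\xi'),(-,-\xi'))$, we get
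\begin{equation}\label{two}
\big||\xi|^{1/2}-|\xi'|^{1/2}\big|\gtrsim\max(|\xi|,|\xi'|)^{-\tau},\quad\forall~\xi,\xi'\in\Gamma_*,~\xi'\neq\pm\xi.
\end{equation}

\subsubsection{Two known results}
The first one is the local existence theorem \cite[Theorem 1.2]{ABZ}, which we need only for small data. It is written there for $x\in\R^d$. Its proof is the same on a torus, and it is used in that form in \cite[Theorem 1.3]{BFP}; see also \cite[Section 2]{Zh}.

\begin{thm}[\cite{ABZ}]\label{loc}
Let $s>(d+3)/2$. There are $\delta,T>0$ such that each real datum with $\nn{(\eta_0,\psi_0)}_s\leq\delta$ generates a unique solution of \eqref{ww} with
\begin{equation*}
(\eta,\psi,V,B)\in C([-T,T];H^s\times H^s\times H^{s-1/2}\times H^{s-1/2}).
\end{equation*}
\end{thm}

The second one is a statement on formal power series; see \cite[Theorem 1.4]{BFP}.

\begin{thm}[\cite{DZ,CW}]\label{dz}
Let $d=1$, $\Gamma=\Z$ and $w=2^{-1/2}(|D|^{-1/4}\eta+\ii|D|^{1/4}\psi)$. There is a formal symplectic change of variables $w\mapsto w'$, tangent to the identity and commuting with translations, after which the Hamiltonian $\frac12\int(\psi G(\eta)\psi+\eta^2)dx$ of \eqref{ww} is a function of the actions $|w'_k|^2$, up to terms of degree at least five. In particular, the time derivative of each $|w_k'|^2$ has no term of degree less than five.
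\end{thm}

\subsection{Main results}

For a pair $z=(z^+,z^-)$ of functions of zero mean and $J=(\sigma,\xi)$, we write $z_J=z^\sigma_\xi$. Let $s_0=d+8$.

\begin{thm}\label{t1}
Let $\Gamma$ be any lattice and $s\geq s_0$. There are a change of unknowns $(\eta,\psi)\mapsto z$ and a vector field
\begin{equation*}
X(z)=Lz+P(z)+R(z),
\end{equation*}
both given by formulas independent of $s$, with the following properties.
\begin{itemize}
\item[i)] We have
\begin{equation*}
(Lz)^\sigma=-\ii\sigma|D|^{1/2}z^\sigma,\qquad P(z)^\sigma=-\ii T_{V\cdot\xi+\sigma\gamma}z^\sigma.
\end{equation*}
The symbols $V\cdot\xi$ and $\gamma$ are analytic functions of $z\in(H_0^s)^2$ for the norms $|\cdot|_{1,s-d-2}$ and $|\cdot|_{1/2,s-d-2}$. They vanish at $z=0$, and $\gamma$ is even in $\xi$. The map $R:(H^s_0)^2\to(H^s_0)^2$ is analytic and vanishes to second order at $0$.
\item[ii)] If $(\eta,\psi)$ is real and $\nn{(\eta,\psi)}_s$ is small, then $z^-=\overline{z^+}$ and
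\begin{equation}\label{equiv}
\|z\|_s\simeq\nn{(\eta,\psi)}_s,\qquad\|z^+-\eta-\ii|D|^{1/2}\psi\|_{s-1}\lesssim\|z\|_s^2.
\end{equation}
\item[iii)] Each small solution in the class of Theorem \ref{loc} gives a solution $z\in C_tH^s\cap C_t^1H^{s-1}$ of $\dot z=X(z)$.
\end{itemize}
\end{thm}

For a weight $\theta:\Gamma_*\to\R$, let
\begin{equation*}
N_\theta(z)=\sum_{\xi\in\Gamma_*}\theta(\xi)z^+_\xi z^-_{-\xi}.
\end{equation*}
When $z^-=\overline{z^+}$, this equals $\sum\theta(\xi)|z_\xi^+|^2$.

\begin{thm}\label{t2}
Let $\Gamma$ be non-resonant with exponent $\tau$. There are $s_*\geq\nu_*\geq1$, depending only on $d$ and $\tau$, such that the following holds for $s\geq s_*$. Let $z\in C_tH^s\cap C^1_tH^{s-1}$ solve $\dot z=X(z)$ on an interval containing $0$, with $\sup_t\|z(t)\|_s\leq\delta$ and $\delta$ small. Then
\begin{equation}\label{quintic}
|N_\theta(z(t))-N_\theta(z(0))|\lesssim\delta^3+\delta^5|t|
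\end{equation}
for $\theta(\xi)=|\xi|^{2s}$, and also uniformly for all $\theta$ with $|\theta(\xi)|\leq|\xi|^{2(s-\nu_*)}$.
\end{thm}

\begin{prop}\label{meas}
For almost every $A\in GL(d,\R)$, the lattice $A\Z^d$ is non-resonant with exponent $\tau=256(2d+1)$.
\end{prop}

These three statements are proved in section \ref{s3}, section \ref{s5} and subsection \ref{s46}, respectively.

\medskip

\noindent\textbf{Proof of Theorem \ref{t}.}~
Take $A$ as in Proposition \ref{meas}, and let $N=N_\theta$ with $\theta=|\xi|^{2s}$. By \eqref{equiv}, there is $K\geq1$ such that
\begin{equation*}
K^{-1}\nn{(\eta,\psi)}_s\leq N(z)^{1/2}\leq K\nn{(\eta,\psi)}_s
\end{equation*}
for small real $(\eta,\psi)$. Suppose that $\nn{(\eta,\psi)}_s\leq4K^2\varepsilon$ on an interval containing $0$ and contained in $\{|t|\leq c_0\varepsilon^{-3}\}$. If $c_0$ and $\varepsilon_0$ are small, \eqref{quintic} gives $N(z(t))\leq4K^2\varepsilon^2$. Hence $\nn{(\eta,\psi)}_s\leq2K^2\varepsilon$ on this interval. By continuity and Theorem \ref{loc}, the solution extends to $|t|\leq c_0\varepsilon^{-3}$ and satisfies \eqref{stab}.

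For fixed $t$, apply \eqref{quintic} with
\begin{equation*}
\theta(\xi)=|\xi|^{2(s-\nu_*)}\mathrm{sgn}\big(|z^+_\xi(t)|^2-|z^+_\xi(0)|^2\big).
\end{equation*}
This gives \eqref{act} with $z^+$ in place of $u$. By \eqref{equiv}, replacing $z^+$ by $u$ costs $O(\varepsilon^3)$.
\qed

\section{Proof of the paralinearization theorem \ref{t1}}\label{s3}

The good unknown and the symmetrizer used below are those of \cite{AM,ABZ}. We give the proof because we need the remainder to be analytic, and we need to know the structure of its Taylor coefficients.

\subsection{The Dirichlet-Neumann operator}
Let
\begin{equation*}
\zeta=\nabla\eta,\qquad\lambda(x,\xi)=\big((1+\zeta\cdot\zeta)|\xi|^2-(\zeta\cdot\xi)^2\big)^{1/2}.
\end{equation*}

\begin{lem}\label{dn}
Let $s\geq d+4$. Then $G(\eta)$ extends to an analytic function of $\eta\in H^s$ with values in $\mathcal{L}(H^s,H^{s-1})$, and $G(\eta)-T_\lambda$ is analytic with values in $\mathcal{L}(H^{s-1},H^{s-1})$.
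\end{lem}

\noindent\textbf{Proof.}~
We expand after flattening the domain, as in \cite{NR}. Let $\eta$ be real and small. The function $\varphi(x,y)=\phi(x,y+\eta(x))$, $y<0$, has a square integrable gradient and solves
\begin{equation*}
\mathrm{div}_{x,y}\big((1+Q)\nabla_{x,y}\varphi\big)=0,\quad\varphi|_{y=0}=\psi,\qquad
Q=\begin{pmatrix}0&-\zeta\\-\zeta^T&\zeta\cdot\zeta\end{pmatrix}.
\end{equation*}
In $L^2(\R_-;\mathbb{C}^{d+1})$, let $\Pi(\xi)$ be the orthogonal projection onto the closure of $\{(\ii\xi f,f'):f\in C_c^\infty(-\infty,0)\}$. Let $h(\xi)=(\ii\xi,|\xi|)e^{|\xi|y}$, and let $h^*(\xi)$ be the scalar product with $h(\xi)$. We use the same letters for the corresponding Fourier multipliers. Then $\Pi h=0$ and $h^*h=|D|$.

The boundary condition says that $\nabla_{x,y}\varphi-h\psi$ is in the range of $\Pi$, and the equation says that $\Pi(1+Q)\nabla_{x,y}\varphi=0$. Thus $(1+\Pi Q)\nabla_{x,y}\varphi=h\psi$. By Green's formula $G(\eta)\psi=h^*(1+Q)\nabla_{x,y}\varphi$, whence
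\begin{equation}\label{series}
G(\eta)=|D|+\sum_{n\geq0}(-1)^nh^*Q(\Pi Q)^nh.
\end{equation}

We estimate this series using $\cX=L^\infty(\R_-;\mathbb{C}^{d+1})$. The operator $\Pi(0)$ is the projection onto the last component. For $\xi\neq0$, the Dirichlet Green function of $|\xi|^2-\partial_y^2$ is $(e^{-|\xi||y-y'|}-e^{|\xi|(y+y')})/(2|\xi|)$. Therefore $\Pi(\xi)-\Pi(0)$ has the integral kernel
\begin{equation*}
|\xi|\big(M_{\mathrm{sgn}(y-y')}(\xi)e^{-|\xi||y-y'|}+M_0(\xi)e^{|\xi|(y+y')}\big),
\end{equation*}
where the matrices $M_\pm,M_0$ are smooth and homogeneous of degree $0$. It follows that the symbols $\Pi:\cX\to\cX$, $h:\mathbb{C}\to\cX$ and $h^*:\cX\to\mathbb{C}$ satisfy
\begin{equation*}
|\Pi|_{0,1}+|h|_{1,1}+|h^*|_{0,1}<\infty.
\end{equation*}
Let $H^r(\cX)$ be defined by the norm $(\sum\langle\xi\rangle^{2r}\|f_\xi\|_\cX^2)^{1/2}$. By \eqref{p3}, multiplication by $Q$ has norm $O(\|\eta\|_s)$ on $H^{s-1}(\cX)$ and on $H^{s-2}(\cX)$, also for complex $\eta$. So \eqref{series} converges geometrically in $\mathcal{L}(H^r,H^{r-1})$ for $r=s,s-1$. This proves the first assertion.

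Let $b_n=Q(x)(\Pi(\xi)Q(x))^nh(\xi)$, so that $|b_n|_{1,1}\leq(K\|\eta\|_s)^{n+1}$. The operators $E_n=Q(\Pi Q)^nh-T_{b_n}$ satisfy $E_0=(Q-T_Q)h$ and
\begin{equation*}
E_{n+1}=Q\Pi E_n+Q(\Pi T_{b_n}-T_{\Pi b_n})+(Q-T_Q)T_{\Pi b_n}+(T_QT_{\Pi b_n}-T_{b_{n+1}}).
\end{equation*}
By \eqref{p1}, \eqref{p3} and induction, $E_n:H^{s-1}\to H^{s-1}(\cX)$ has norm at most $(K\|\eta\|_s)^{n+1}$, with a larger $K$. We apply $h^*$, use \eqref{p1} once more and sum over $n$. This proves the second assertion with the symbol
\begin{equation*}
|\xi|+h^*(\xi)Q(x)\big(1+\Pi(\xi)Q(x)\big)^{-1}h(\xi)
\end{equation*}
in place of $\lambda$.

It remains to identify this symbol. For a constant real $\zeta$, the derivation of \eqref{series} shows that it is the conormal derivative $(1+\zeta\cdot\zeta)\beta-\ii\zeta\cdot\xi$ of the decaying solution $e^{\ii\xi\cdot x+\beta y}$. Since $(1+\zeta\cdot\zeta)\beta^2-2\ii(\zeta\cdot\xi)\beta-|\xi|^2=0$, it equals $\lambda$. The equality extends to complex $\zeta$ by analyticity.
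\qed

\subsection{The good unknown and the symmetrization}
We now prove Theorem \ref{t1}. In Steps 1 and 2, $\cO^r$ stands for an analytic function of $(\eta,\psi)\in(H^s_0)^2$ with values in $H^r$ which vanishes at the origin. A dot denotes the derivative along the vector field \eqref{ww}. By Lemma \ref{dn}, $\zeta,V,B,\dot\eta,\dot\psi=\cO^{s-1}$. The same lemma with $s-1$ and $s-2$ in place of $s$ shows that
\begin{equation*}
a:=1+\dot B+V\cdot\nabla B=1+\cO^{s-2},\qquad\dot a=\cO^{s-3}.
\end{equation*}
Let $\omega=\psi-T_B\eta=\cO^s$. From $V=\nabla\psi-B\zeta$ and \eqref{p3},
\begin{equation}\label{good}
V+T_\zeta B=\nabla\omega+T_{\nabla B}\eta+\cO^{s+1}=\nabla\omega+\cO^s.
\end{equation}

\smallskip

\textbf{Step 1: the equation for $\eta$.}
For smooth real data, $V$ and $B$ are the traces of the harmonic functions $\nabla_x\phi$ and $\partial_y\phi$. The chain rule then gives $\partial_jB-\zeta\cdot\partial_jV=G(\eta)V_j+\zeta_jG(\eta)B$. Since $G(\eta)\psi=B-V\cdot\zeta$, we obtain
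\begin{equation*}
\nabla G(\eta)\psi+(V\cdot\nabla)\zeta=G(\eta)V+\zeta G(\eta)B.
\end{equation*}
This identity extends to complex data by density and analyticity. By Lemma \ref{dn}, Lemma \ref{para} and \eqref{good}, its right-hand side equals
\begin{equation*}
T_\lambda V+T_\zeta T_\lambda B+\cO^{s-1}=T_\lambda(V+T_\zeta B)+\cO^{s-1}=\nabla T_\lambda\omega+\cO^{s-1}.
\end{equation*}
Also $(V\cdot\nabla)\zeta=\nabla(T_V\cdot\nabla\eta)+\cO^{s-1}$. As $G(\eta)\psi$ has zero mean, we conclude that
\begin{equation}\label{eta}
\dot\eta+T_V\cdot\nabla\eta-T_\lambda\omega=\cO^s.
\end{equation}

\smallskip

\textbf{Step 2: the equation for $\omega$.}
Up to a constant, $\dot\psi=-\eta-\frac12V\cdot V-B\,V\cdot\zeta+\frac12B^2$. By \eqref{p3},
\begin{equation*}
\dot\psi=-\eta-T_V\cdot V-T_{V\cdot\zeta}B+T_B(B-V\cdot\zeta)+\cO^{s+1}.
\end{equation*}
The last paraproduct is $T_B\dot\eta$. By \eqref{p2} and \eqref{good},
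\begin{equation*}
T_V\cdot V+T_{V\cdot\zeta}B=T_V\cdot(V+T_\zeta B)+\cO^{s+1}=T_V\cdot\nabla\omega+T_{V\cdot\nabla B}\eta+\cO^{s+1}.
\end{equation*}
Since $\dot\omega=\dot\psi-T_B\dot\eta-T_{\dot B}\eta$, it follows that
\begin{equation}\label{omega}
\dot\omega+T_V\cdot\nabla\omega+T_a\eta=\cO^{s+1}.
\end{equation}

\smallskip

\textbf{Step 3: the unknown $z$.}
Let $p=a^{1/2}$, $q=(\lambda/|\xi|)^{1/2}$ and
\begin{equation}\label{defz}
\tilde\eta=T_p\eta,\qquad\tilde\omega=T_q\omega,\qquad z^\sigma=\tilde\eta+\ii\sigma|D|^{1/2}\tilde\omega.
\end{equation}
The map $(\eta,\psi)\mapsto(\tilde\eta,\tilde\omega)$ is analytic on $(H_0^s)^2$ and tangent to the identity, so it has an analytic inverse. Hence $(\eta,\psi)$, and every $\cO^r$ above, is an analytic function of $z\in(H_0^s)^2$. The operator $T_q$ is close to the identity on $H_0^{s+1/2}$. Thus $\omega=T_q^{-1}\tilde\omega$ is an analytic function of $z$ with values in $H^{s+1/2}_0$.

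Let $X$ be the vector field \eqref{ww} written in the unknown $z$. Apply $T_p$ to \eqref{eta} and $|D|^{1/2}T_q$ to \eqref{omega}. We have
\begin{equation*}
p\lambda=(a\lambda)^{1/2}|\xi|^{1/2}q,\qquad|\xi|^{1/2}qa=(a\lambda)^{1/2}p.
\end{equation*}
The terms $T_{\dot p}\eta$, $|D|^{1/2}T_{\dot q}\omega$ and all the composition errors given by \eqref{p1} are analytic in $z$ with values in $H^s_0$. Modulo such terms,
\begin{equation*}
\begin{aligned}
(\partial_t+T_V\cdot\nabla)\tilde\eta&=T_{(a\lambda)^{1/2}}|D|^{1/2}\tilde\omega,\\
(\partial_t+T_V\cdot\nabla)|D|^{1/2}\tilde\omega&=-T_{(a\lambda)^{1/2}}\tilde\eta.
\end{aligned}
\end{equation*}
This is i), with $\gamma=(a\lambda)^{1/2}-|\xi|^{1/2}$. The remainder vanishes to second order because the linearization of $X$ at $0$ is $L$.

\smallskip

\textbf{Step 4: verification of ii) and iii).}
For real data, $p$ and $q$ are real and even in $\xi$, so $\tilde\eta$ and $\tilde\omega$ are real. By \eqref{good}, $\|\omega\|_{s+1/2}\lesssim\nn{(\eta,\psi)}_s$, which bounds $\|z\|_s$. Conversely, $\|(\eta,\psi)\|_s+\|\omega\|_{s+1/2}\lesssim\|z\|_s$ by Step 3. From $B=\dot\eta+V\cdot\zeta$, \eqref{p3} and \eqref{eta} we get
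\begin{equation*}
B-T_\zeta\cdot V=T_\lambda\omega+\cO^s.
\end{equation*}
Together with \eqref{good} and the smallness of $\zeta$, this yields $\|(V,B)\|_{s-1/2}\lesssim\|z\|_s$. The second bound in \eqref{equiv} holds because $(\eta,\psi)\mapsto(\tilde\eta,\tilde\omega)$ is tangent to the identity.

Along a solution, \eqref{good} shows that $z\in C_tH^s$. Since $(\eta,\psi)\in C^1_tH^{s-1}$, the chain rule gives $\dot z=X(z)$, and $X(z)\in C_tH^{s-1}$ by i). Theorem \ref{t1} is proved.
\qed

\subsection{The Taylor coefficients}
Write $X=L+X_2+X_3+\cdots$, where
\begin{equation*}
X_n(z)_{(\sigma,\xi)}=\sum_{\xi_1+\cdots+\xi_n=\xi}X_n^\sigma(J_1,\ldots,J_n)z_{J_1}\cdots z_{J_n}.
\end{equation*}
The kernel $X_n^\sigma$ is symmetric, and is zero when $\xi_1+\cdots+\xi_n=0$.

From now on, \emph{$\nu$ denotes exponents which may change from line to line but never depend on $s$}. They depend only on $d$, on $\tau$, and on the number of derivatives under consideration.

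\begin{defn}
Let $\kappa$ range over lists of fixed length of signs and points of $\Gamma$, and let $\mu\geq1$ be the maximum of $1$ and the norms of these points. We write $f(\xi;\kappa)\in S^m$ if, for each $j$, there are $K$ and $\nu$ such that $f(\cdot;\kappa)$ is $C^j$ on $\{\xi\in\R^d:|\xi|>K\mu^\nu\}$ and satisfies there
\begin{equation*}
|\partial_\xi^\alpha f(\xi;\kappa)|\leq K\mu^\nu|\xi|^{m-|\alpha|},\quad|\alpha|\leq j.
\end{equation*}
\end{defn}

Clearly $S^mS^{m'}\subset S^{m+m'}$. If $f\in S^m$ and $|l|\lesssim\mu$, then $f(\xi+l)-f(\xi)\in S^{m-1}$.

\begin{prop}\label{ker}
Let $n=2,3$. The kernels $X_n^\sigma$ extend to all $\xi_1,\ldots,\xi_n\in\R^d\setminus\{0\}$, with the following properties.
\begin{itemize}
\item[i)] They are symmetric and invariant under the simultaneous action of $O(d)$ on the frequencies. They change sign when all of $\sigma,\sigma_1,\ldots,\sigma_n$ are reversed.
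\item[ii)] There is $m_0\geq0$, independent of $s$ and $\Gamma$, such that $|X_n^\sigma(\bJ)|\lesssim|\bJ|^{m_0}$ on the lattice and
\begin{equation*}
X_n^\sigma\big((\sigma_1,\xi-k/2),(\sigma_2,-\xi-k/2),J_3,\ldots,J_n\big)\in S^{m_0},
\end{equation*}
where $k\in\Gamma$ and the indices $J_3,\ldots,J_n$ are parameters.
\item[iii)] For a list $\kappa$ of $n-1$ indices and $|\xi|>K\mu$,
\begin{equation}\label{high}
nX_n^\sigma((\sigma',\xi),\kappa)=-\ii\delta_{\sigma\sigma'}\big(\mathsf{v}(\kappa)\cdot\xi+\sigma\mathsf{g}(\xi;\kappa)\big)+\mathsf{r}^{\sigma\sigma'}(\xi;\kappa).
\end{equation}
Here $|\mathsf{v}|\lesssim\mu^\nu$, the symbol $\mathsf{g}\in S^{1/2}$ is even in $\xi$, and
\begin{equation}\label{flip}
\mathsf{r}^{\sigma\sigma'}\in S^0,\qquad\mathsf{r}^{++}-\mathsf{r}^{--}\in S^{-1/2}.
\end{equation}
\end{itemize}
\end{prop}

\noindent\textbf{Proof.}~
\textbf{Step 1: the form of the kernels.}
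Call a function of $(\xi_1,\ldots,\xi_n)$ \emph{elementary} if it is a finite sum of products of factors of the two types
\begin{equation*}
m(\xi_I),\qquad\chi(|\xi_I|/|\xi_{I'}|).
\end{equation*}
Here $I$ and $I'$ are disjoint, and $m$ is smooth and positively homogeneous of \emph{integer} degree away from $0$, with some assigned value at $0$. The cutoff is taken to be zero when $\xi_{I'}=0$. Multilinear operators with elementary kernels are stable under products, paraproducts, the multipliers $m(D)$ and substitution. Hence they are also stable under the formal inversion of a series tangent to the identity.

For a trigonometric polynomial $f$, the harmonic function $e^{y|D|}f$ gives
\begin{equation*}
G(\eta)\sum_{j\geq0}\frac{\eta^j}{j!}|D|^jf=\sum_{j\geq0}\frac{\eta^j}{j!}\big(|D|^{j+1}f-\nabla\eta\cdot\nabla|D|^jf\big).
\end{equation*}
This is the recursion of Craig and Sulem \cite{CS}. It expresses the Taylor coefficients of $G$ through products, $|D|$ and $\nabla$. The Taylor coefficients of $q$ are polynomials in $\zeta\cdot\zeta$ and $(\zeta\cdot\xi)^2/|\xi|^2$. So the Taylor coefficients of $V$, $B$, $a$, of $(\eta,\psi)\mapsto(\tilde\eta,\tilde\omega)$ and its inverse, and of the vector field in the unknowns $(\tilde\eta,\tilde\omega)$, all have elementary kernels.

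The operations involved do not depend on $\Gamma$. They make sense for finite sums of exponentials with arbitrary real frequencies, and they commute with $O(d)$. This defines the extension. Moreover, $V$, $B$, $\tilde\omega$ are odd in $\psi$, while $a$, $\tilde\eta$ are even. Hence $\partial_t\tilde\eta$ contains only terms of odd degree in $\tilde\omega$, and $\partial_t\tilde\omega$ only terms of even degree. By \eqref{defz},
\begin{equation*}
\tilde\eta_\xi=\frac12\sum_\sigma z^\sigma_\xi,\qquad\tilde\omega_\xi=\frac{1}{2\ii|\xi|}\sum_\sigma\sigma|\xi|^{1/2}z_\xi^\sigma.
\end{equation*}
Setting $\sigma_0=\sigma$ and $\xi_0=\xi_1+\cdots+\xi_n$, we therefore have
\begin{equation}\label{form}
X_n^\sigma(\bJ)=\sum_{\substack{Y\subset\{0,\ldots,n\}\\ \#Y~\textrm{odd}}}e_Y(\xi_1,\ldots,\xi_n)\prod_{j\in Y}\sigma_j|\xi_j|^{1/2},
\end{equation}
where the $e_Y$ are elementary, $O(d)$-invariant and independent of the signs. This proves i).

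\smallskip

\textbf{Step 2: large frequencies.}
A point of $\Gamma$ is zero or has norm at least $1$, so the bound on the lattice in ii) follows from \eqref{form}. In the situations of ii) and iii), each $\xi_I$ is either a point of $\Gamma$ of size $O(\mu)$ independent of $\xi$, or is $\pm\xi+l$ with $|l|\lesssim\mu$. For $|\xi|>K\mu$, all the cutoffs are thus independent of $\xi$. The remaining factors are either independent of $\xi$ and $O(\mu^\nu)$, or are smooth homogeneous functions of $\pm\xi+l$. This gives the rest of ii).

In the situation of iii), Taylor's formula in $l$ gives a finite expansion
\begin{equation}\label{exp}
nX_n^\sigma((\sigma',\xi),\kappa)=\sum_{j\geq0}x_j^{\sigma\sigma'}(\xi;\kappa)\mod S^{-1/2},
\end{equation}
where $x_j^{\sigma\sigma'}\in S^{j/2}$ is homogeneous of degree $j/2$ in $\xi$. The set $Y$ in \eqref{form} contributes only to those $j$ which have the parity of $\#(Y\cap\{0,1\})$. It follows that $x_0^{++}=x_0^{--}$.

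Let $\mathsf{v}$ and $\mathsf{g}$ be the symmetric kernels of the parts of degree $n-1$ of $V$ and $\gamma$. By Step 1, $\mathsf{v}=O(\mu^\nu)$, and $\mathsf{g}$ is a combination, with coefficients $O(\mu^\nu)$, of finitely many smooth even functions homogeneous of degree $1/2$. Define $\mathsf{r}$ by \eqref{high}. It has an expansion of the form \eqref{exp}, with the same term of degree $0$.

For $\xi\in\Gamma$ with $|\xi|>K\mu$, the first term on the right of \eqref{high} is $n$ times the kernel of the part of degree $n$ of $P$. Indeed, the cutoff in $T$ removes the terms in which the large frequency belongs to the symbol. So $\mathsf{r}$ is $n$ times the kernel of the part of degree $n$ of $R$. Since $R$ is analytic on $(H_0^{s_0})^2$, this kernel stays bounded as $\xi\to\infty$ in $\Gamma$ with $\kappa$ fixed. Taking $\xi=j\xi'$ with $\xi'\in\Gamma_*$ and $j\to\infty$, we see that the terms of positive degree in the expansion of $\mathsf{r}$ vanish in every lattice direction. These directions are dense, so those terms vanish identically. Thus $\mathsf{r}^{\sigma\sigma'}=x_0^{\sigma\sigma'}$ modulo $S^{-1/2}$, which proves \eqref{flip}.
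\qed

\section{The homological equations}\label{s4}

Until subsection \ref{s46}, the lattice is non-resonant with exponent $\tau$, and $s\geq\max(s_0,m_0+1)$.

\subsection{Formulation of the homological equations}
A \emph{form} of degree $n$ is a formal sum
\begin{equation*}
\cC(z)=\sum_{\xi_1+\cdots+\xi_n=0}c(J_1,\ldots,J_n)z_{J_1}\cdots z_{J_n}
\end{equation*}
with a symmetric kernel $c$. Its derivative $d\cC[L]$ along $L$ has the kernel $-\ii\Omega c$. Its derivative $d\cC[X_m]$ is the form of degree $n+m-1$ with the kernel
\begin{equation}\label{lie}
f(\bJ)=n\binom{n+m-1}{m}^{-1}\sum_{\#I=m}\ \sum_{\sigma=\pm}c\big((\sigma,\xi_I),\bJ_{I^c}\big)X_m^\sigma(\bJ_I),
\end{equation}
where the terms with $\xi_I=0$ are omitted. The derivative of $N_\theta+\cC_3+\cC_4$ along $X$ has no term of degree less than five if
\begin{align}
d\cC_3[L]&=-F_3,\qquad F_3:=dN_\theta[X_2],\label{h3}\\
d\cC_4[L]&=-F_4,\qquad F_4:=dN_\theta[X_3]+d\cC_3[X_2].\label{h4}
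\end{align}
We denote the kernels of $\cC_n$ and $F_n$ by $c_n$ and $f_n$. The equations then read $\ii\Omega c_n=f_n$.

To describe the terms with two large frequencies, let $\kappa=(J_3,\ldots,J_n)$, $k=\xi_3+\cdots+\xi_n$ and
\begin{equation*}
c^{\sigma_1\sigma_2}(\xi;\kappa)=c\big((\sigma_1,\xi-k/2),(\sigma_2,-\xi-k/2),\kappa\big).
\end{equation*}

\begin{defn}\label{reg}
A form is regular if $|c(\bJ)|\lesssim|\bJ|^{2s+\nu}$ on the lattice and each $c^{\sigma_1\sigma_2}$ has an extension in $S^{2s}$. A regular form is
\begin{itemize}
\item diagonal, if $c^{++},c^{--}\in S^{2s-1/2}$;
\item balanced, if $c^{+-}-c^{-+}\in S^{2s-1/2}$.
\end{itemize}
If the kernel is defined for all non-zero real frequencies, these terms refer to that extension.
\end{defn}

Suppose that $|\xi_1|\geq|\xi_2|\geq\cdots\geq|\xi_n|$, so that $|\xi_1|\simeq|\xi_2|$. Using the first condition when $|\xi_1|\lesssim|\xi_3|^\nu$ and the second one otherwise, we see that a regular form of degree $n\geq3$ satisfies the tame estimate
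\begin{equation}\label{tame}
|c(\bJ)|\lesssim|\xi_1|^s|\xi_2|^s|\xi_3|^\nu.
\end{equation}
By the Cauchy-Schwarz inequality, it is a bounded $n$-linear form on $(H_0^s)^2$ as soon as $s\geq\nu+d$.

\begin{prop}\label{hom}
For every weight $\theta$, the equations \eqref{h3}-\eqref{h4} are solved by
\begin{equation}\label{sol}
c_n=\frac{f_n}{\ii\Omega}\quad\textrm{if}~\Omega\neq0,\qquad c_n=0\quad\textrm{if}~\Omega=0.
\end{equation}
Moreover, the following estimates are satisfied.
\begin{itemize}
\item[i)] If $|\theta(\xi)|\leq|\xi|^{2r}$ with $r\geq0$, then $|c_n|+|f_n|\lesssim|\bJ|^{2r+2m_0+\tau}$ for $n=3,4$, uniformly in $\theta$.
\item[ii)] If $\theta(\xi)=|\xi|^{2s}$, then $F_3,F_4$ are regular, and $\cC_3,\cC_4$ are regular and diagonal.
\end{itemize}
\end{prop}

The proof occupies the next four subsections.

\subsection{The derivative of a regular form}

\begin{lem}\label{der}
Let $\cC$ be regular, diagonal and balanced, with a kernel defined for all non-zero real frequencies of sum zero. Then for $m=2,3$ the form $d\cC[X_m]$, with the kernel \eqref{lie}, is regular and balanced.
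\end{lem}

\noindent\textbf{Proof.}~
The bound on the lattice follows from Proposition \ref{ker} ii). Let $\xi_1=\xi-k/2$ and $\xi_2=-\xi-k/2$. We sort the terms of \eqref{lie} according to $I\cap\{1,2\}$.

If $1,2\notin I$, the term is $c^{\sigma_1\sigma_2}(\xi;\kappa')$, for a list $\kappa'$ of size $O(\mu)$, times a factor $O(\mu^\nu)$ independent of $\xi,\sigma_1,\sigma_2$. It has the required properties.

If $1,2\in I$, the factor $c$ is independent of $\xi$ and is $O(\mu^{2s+\nu})$, while the factor $X_m^\sigma$ is in $S^{m_0}$. For $|\xi|\geq\mu$ we have $\mu^{2s}|\xi|^{m_0}\leq\mu^{m_0+1}|\xi|^{2s-1}$. So the term is in $S^{2s-1}$, with exponents independent of $s$.

The other sets come in pairs $I=\{1\}\cup I'$ and $I=\{2\}\cup I'$. Let $l=\xi_{I'}$. By \eqref{high}, omitting the parameters and a constant factor, such a pair contributes
\begin{align}
&-\ii c^{\sigma_1\sigma_2}(\xi+l/2)\,\mathsf{v}\cdot\xi_1-\ii c^{\sigma_1\sigma_2}(\xi-l/2)\,\mathsf{v}\cdot\xi_2\label{d1}\\
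&-\ii c^{\sigma_1\sigma_2}(\xi+l/2)\,\sigma_1\mathsf{g}(\xi_1)-\ii c^{\sigma_1\sigma_2}(\xi-l/2)\,\sigma_2\mathsf{g}(\xi_2)\label{d2}\\
&+\sum_\sigma\Big(c^{\sigma\sigma_2}(\xi+l/2)\,\mathsf{r}^{\sigma\sigma_1}(\xi_1)+c^{\sigma_1\sigma}(\xi-l/2)\,\mathsf{r}^{\sigma\sigma_2}(\xi_2)\Big).\label{d3}
\end{align}
With $c_\pm=c^{\sigma_1\sigma_2}(\xi\pm l/2)$, the line \eqref{d1} equals
\begin{equation*}
-\ii(c_+-c_-)\,\mathsf{v}\cdot\xi+\frac{\ii}{2}(c_++c_-)\,\mathsf{v}\cdot k.
\end{equation*}
This is a linear operation on $c^{\sigma_1\sigma_2}$ which preserves every class $S^{m'}$ and does not depend on $\sigma_1,\sigma_2$. So it preserves regularity and balance.

If $\sigma_1=\sigma_2$, the line \eqref{d2} is in $S^{2s}$ because $\cC$ is diagonal. If $\sigma_1=-\sigma_2$, the evenness of $\mathsf{g}$ shows that it equals
\begin{equation*}
-\ii\sigma_1\big(c_+\mathsf{g}(\xi-k/2)-c_-\mathsf{g}(\xi+k/2)\big)\in S^{2s-1/2}.
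\end{equation*}

The line \eqref{d3} is in $S^{2s}$. When $\sigma_1=-\sigma_2$, we use \eqref{flip} and the fact that $\cC$ is diagonal and balanced. Modulo $S^{2s-1/2}$, the line is then $c^{+-}(\xi)(\mathsf{r}^{++}(\xi_1)+\mathsf{r}^{++}(\xi_2))$, which does not depend on $\sigma_1$.
\qed

\subsection{Solution of the homological equation \eqref{h3}}\label{s43}
Let $\xi_1+\xi_2+\xi_3=0$ in $\R^d$, with $|\xi_1|\geq|\xi_2|\geq|\xi_3|>0$. Then $|\xi_1|^{1/2}\leq|\xi_2|^{1/2}+\frac12|\xi_3|^{1/2}$, and so for all signs
\begin{equation}\label{three}
|\Omega(J_1,J_2,J_3)|\geq\frac12|\xi_3|^{1/2}.
\end{equation}
Thus \eqref{sol} is the unique solution of \eqref{h3}.

Now let $\theta=|\xi|^{2s}$. The kernel of $N_\theta$ is $\frac12|\xi_1|^{2s}$ if $\sigma_1\neq\sigma_2$ and $0$ otherwise. It is regular, diagonal and balanced, so $F_3$ is regular and balanced by Lemma \ref{der}. If $\sigma_1=\sigma_2$, then $1/\Omega\in S^{-1/2}$. If $\sigma_1=-\sigma_2$, then $1/\Omega-\sigma_3|\xi_3|^{-1/2}\in S^{-1/2}$. Hence $\cC_3$ is regular, diagonal and balanced, and by \eqref{three} its kernel is defined for all non-zero real frequencies. A second application of Lemma \ref{der} shows that
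\begin{equation}\label{f4a}
F_4~\textrm{is regular and balanced}.
\end{equation}

By Proposition \ref{ker} i) and \eqref{lie}, the kernels $f_3$, $c_3$, $f_4$ are $O(d)$-invariant. When all the signs are reversed, $f_3$ and $\Omega$ change sign, so $c_3$ does not. Therefore
\begin{equation}\label{f4b}
f_4~\textrm{is $O(d)$-invariant and odd under the reversal of all signs}.
\end{equation}

\subsection{The resonant coefficients}

\begin{lem}\label{null}
For every weight $\theta$, the kernel $f_4$ vanishes on all lattice quadruples with $\Omega(\bJ)=0$.
\end{lem}

\noindent\textbf{Proof.}~
The kernel of $N_\theta$ is invariant under $J\mapsto\bar J$. By Proposition \ref{ker} i), applied with $-\mathrm{Id}\in O(d)$, we have $X^{-\sigma}_m(\bar\bJ)=-X_m^\sigma(\bJ)$. So $f_3$ is odd, $c_3$ is even and $f_4$ is odd under $\bJ\mapsto\bar\bJ$. If $\bJ$ is trivial, then $\bar\bJ$ is a permutation of $\bJ$, and $f_4(\bJ)=0$.

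Otherwise $\bJ$ is collinear, and its frequencies lie in $\Z\xi_*$ for some $\xi_*\in\Gamma_*$. The functions with spectrum in $\Z\xi_*$ form a subspace which is invariant under \eqref{ww} and under the change of unknowns. On it, \eqref{ww} is the one dimensional system with period $2\pi/|\xi_*|$, to which Theorem \ref{dz} applies after scaling.

Express the formal series $\sum_{\xi\in\Z\xi_*\setminus\{0\}}2|\xi|^{1/2}\theta(\xi)|w'_\xi|^2$ in the unknown $z$. By momentum conservation, each monomial receives only finitely many contributions. We obtain a series $N_\theta+\hat\cC_3+\hat\cC_4+\cdots$ on the subspace, whose derivative along $X$ has no term of degree less than five. In degree three, this says that $\hat\cC_3$ solves \eqref{h3}. By uniqueness it is the restriction of $\cC_3$. In degree four, it then says that $f_4=\ii\Omega\hat c_4$ for frequencies in $\Z\xi_*$. Hence $f_4(\bJ)=0$.
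\qed

\medskip

Lemma \ref{null} shows that \eqref{sol} solves \eqref{h4}. Assertion i) of Proposition \ref{hom} follows from \eqref{lie}, Proposition \ref{ker} ii), \eqref{three} and Definition \ref{nr}.

\subsection{Estimate of the solution of \eqref{h4}}
Let $\theta=|\xi|^{2s}$. It remains to verify the symbol conditions for $c_4^{\sigma_1\sigma_2}(\xi;\kappa)$, where $\kappa=(J_3,J_4)$. We write
\begin{equation*}
\Omega=\sigma_1|\xi-k/2|^{1/2}+\sigma_2|\xi+k/2|^{1/2}+\Omega_0,\qquad\Omega_0=\sigma_3|\xi_3|^{1/2}+\sigma_4|\xi_4|^{1/2}.
\end{equation*}
By \eqref{two}, either $|\Omega_0|\gtrsim\mu^{-\tau}$, or $\sigma_4=-\sigma_3$ and $\xi_4=\pm\xi_3$. This leaves four cases.

\smallskip

\textbf{Case 1: $\sigma_1=\sigma_2$.} Then $1/\Omega\in S^{-1/2}$, and $c_4^{\sigma_1\sigma_2}\in S^{2s-1/2}$ by \eqref{f4a}.

\smallskip

\textbf{Case 2: $\sigma_1=-\sigma_2$ and $|\Omega_0|\gtrsim\mu^{-\tau}$.} We have $\Omega-\Omega_0\in S^{-1/2}$, so $|\Omega|\geq|\Omega_0|/2$ for $|\xi|>K\mu^\nu$. Thus $1/\Omega\in S^0$ and $c_4^{\sigma_1\sigma_2}\in S^{2s}$.

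\smallskip

\textbf{Case 3: $\sigma_1=-\sigma_2$ and $J_4=\bar J_3$.} Then $k=0$, so $\Omega$ vanishes identically and $c_4^{\sigma_1\sigma_2}=0$.

\smallskip

\textbf{Case 4: $\sigma_1=-\sigma_2$, $\sigma_4=-\sigma_3$ and $\xi_4=\xi_3$.} Here
\begin{equation}\label{div}
\Omega=-\frac{4\sigma_1\,\xi\cdot\xi_3}{\Lambda(\xi)},
\end{equation}
where
\begin{equation*}
\Lambda(\xi)=\big(|\xi-\xi_3|+|\xi+\xi_3|\big)\big(|\xi-\xi_3|^{1/2}+|\xi+\xi_3|^{1/2}\big)\in S^{3/2}.
\end{equation*}
Reversing all the signs only exchanges $J_3$ and $J_4$ within $\kappa$. So \eqref{f4b} gives $f_4^{-+}=-f_4^{+-}$. Since $F_4$ is balanced,
\begin{equation}\label{gain}
f_4^{+-}=\frac12(f_4^{+-}-f_4^{-+})\in S^{2s-1/2}.
\end{equation}

Next let $\xi\in\R^d$ be orthogonal to $\xi_3$. The reflection which sends $\xi$ to $-\xi$ fixes $\xi_3$. Using \eqref{f4b}, and then the symmetry of $f_4$ in its first two arguments, we find
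\begin{equation*}
f_4^{+-}(\xi;\kappa)=f_4^{+-}(-\xi;\kappa)=f_4^{-+}(\xi;\kappa)=-f_4^{+-}(\xi;\kappa).
\end{equation*}
Hence $f:=f_4^{\sigma_1\sigma_2}(\cdot;\kappa)$ vanishes on the hyperplane $\xi\cdot\xi_3=0$.

Let $\mathsf{e}=\xi_3/|\xi_3|$. We claim that $f/(\xi\cdot\mathsf{e})\in S^{2s-3/2}$. Where $|\xi\cdot\mathsf{e}|>|\xi|/4$, this is immediate from \eqref{gain}. Where $|\xi\cdot\mathsf{e}|<|\xi|/2$, it follows from \eqref{gain} and
\begin{equation*}
\frac{f(\xi)}{\xi\cdot\mathsf{e}}=\int_0^1(\mathsf{e}\cdot\nabla f)\big(\xi-t(\xi\cdot\mathsf{e})\mathsf{e}\big)dt,
\end{equation*}
because all the points of the segment have norm between $|\xi|/2$ and $|\xi|$. By \eqref{div},
\begin{equation*}
\frac{f}{\ii\Omega}=\frac{\ii\sigma_1}{4|\xi_3|}\,\Lambda\,\frac{f}{\xi\cdot\mathsf{e}}\in S^{2s}.
\end{equation*}
A lattice quadruple of this type with $\xi\neq0$ and $\xi\cdot\xi_3=0$ would be resonant without being trivial or collinear. There is none, so this symbol extends the kernel \eqref{sol}.

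\smallskip

The four cases show that $\cC_4$ is regular and diagonal. Together with subsection \ref{s43}, this finishes the proof of Proposition \ref{hom}.
\qed

\subsection{The measure estimate}\label{s46}
We prove Proposition \ref{meas}. Fix the signs and $\mathbf{n}=(n_1,\ldots,n_4)\in(\Z^d\setminus\{0\})^4$ with $\sum n_j=0$, and let $\Omega(A)=\sum\sigma_j|An_j|^{1/2}$.

\smallskip

\textbf{Exact resonances.}
Grouping parallel vectors, we write $\Omega(A)=\sum_b\alpha_b|Ab|^{1/2}$, where the integer vectors $b$ are pairwise non-parallel and the $\alpha_b$ do not depend on $A$. This function is real analytic on $GL(d,\R)$ and invariant under left multiplication by $O(d)$. If it vanishes on a set of positive measure, it therefore vanishes on $GL(d,\R)$, and by continuity on all matrices. Near a matrix with kernel $\R b$, the function $|Ab|^{1/2}$ is not smooth while the other terms are. Hence all the $\alpha_b$ are zero.

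There are countably many $\mathbf{n}$. So for almost every $A$, the equality $\Omega(A)=0$ implies that all the $\alpha_b$ vanish. Then no line carries exactly one of the $n_j$. Either the quadruple is collinear, or two lines each carry two vectors with opposite signs. In the latter case $\sum n_j=0$ forces each pair to have sum zero, and the quadruple is trivial.

\smallskip

\textbf{Small divisors.}
The number $\Omega(A)$ is a root of the monic polynomial of degree $256$
\begin{equation*}
y\longmapsto\prod_{\iota\in\{\pm1,\pm\ii\}^4}\Big(y-\sum_{j=1}^4\iota_j|An_j|^{1/2}\Big).
\end{equation*}
By symmetry, its coefficients are integer polynomials of degree at most $64$ in the $|An_j|^2$. Thus they are integer polynomials of degree at most $128$ in the entries of $A$.

Let $\mathcal{B}$ be a ball of matrices. A non-zero integer polynomial $\mathfrak{p}$ of degree at most $128$ satisfies $\sup_{\mathcal{B}}|\mathfrak{p}|\gtrsim_{\mathcal{B}}1$. The Remez inequality of Brudnyi and Ganzburg \cite{BrG} then gives
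\begin{equation*}
\mathrm{meas}\{A\in\mathcal{B}:|\mathfrak{p}(A)|\leq\delta\}\lesssim_{\mathcal{B}}\delta^{1/128},\quad0<\delta\leq1.
\end{equation*}
Take $\delta=|\mathbf{n}|^{-128(4d+1)}$ and apply the Borel-Cantelli lemma. For almost every $A$, all the non-zero coefficients are $\gtrsim_A|\mathbf{n}|^{-128(4d+1)}$ in modulus, for all $\mathbf{n}$. The lowest non-zero coefficient is, up to sign, the product of the non-zero roots, and each root is $O(|\mathbf{n}|^{1/2})$. Hence $\Omega(A)\neq0$ implies $|\Omega(A)|\gtrsim_A|\mathbf{n}|^{-128(4d+2)}$. Since $|\mathbf{n}|\simeq|\bJ|$, the proposition follows.
\qed

\section{Long time stability of the flat surface}\label{s5}

In this section, we prove Theorem \ref{t2}. The vector field $P$ is unbounded, so we first show that the derivative of a regular diagonal form along $P$ is nevertheless bounded. For a form $\cC$ of degree $n$, set
\begin{equation}\label{dp}
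\mathcal{D}_\cC(z)=-\ii\sum_{l\in\Gamma}\ \sum_{\xi_1+\cdots+\xi_n=-l}W_l(\bJ)z_{J_1}\cdots z_{J_n},
\end{equation}
where
\begin{equation*}
W_l(\bJ)=\sum_{j=1}^n\chi\Big(\frac{|l|}{|\xi_j|}\Big)c\big(J_1,\ldots,(\sigma_j,\xi_j+l),\ldots,J_n\big)\big(V_l\cdot\xi_j+\sigma_j\gamma_l(\xi_j)\big).
\end{equation*}
Here $V_l$ and $\gamma_l$ are the Fourier coefficients of the symbols in Theorem \ref{t1}. If $c$ or $z$ has finite support, the sum is finite and equals $d\cC(z)[P(z)]$.

\begin{lem}\label{bound}
Let $\cC$ be regular and diagonal. If $s\geq\nu+d+2$ for a suitable $\nu$, the series \eqref{dp} converges absolutely and defines an analytic function on $(H^s_0)^2$. Moreover, the forms $\cC^M(z)=\cC(\chi(|D|/M)z)$, $M\geq1$, satisfy $\mathcal{D}_{\cC^M}\to\mathcal{D}_\cC$ pointwise and boundedly on a ball as $M\to\infty$.
\end{lem}

\noindent\textbf{Proof.}~
Let
\begin{equation*}
\beta_l=|V_l|+\sup_{\xi\neq0}\big(|\xi|^{-1/2}|\gamma_l(\xi)|+|\xi|^{1/2}|\nabla\gamma_l(\xi)|\big).
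\end{equation*}
By Theorem \ref{t1}, $\sum\langle l\rangle^{s-d-2}\beta_l\lesssim\|z\|_s$. Order the frequencies so that $|\xi_1|\geq|\xi_2|\geq\cdots$, and let $\mu=\max(1,|l|,|\xi_3|)$, omitting $\xi_3$ if $n=2$. We claim that
\begin{equation}\label{claim}
|W_l(\bJ)|\lesssim\beta_l\,\mu^\nu|\xi_1|^s|\xi_2|^s.
\end{equation}

The left-hand side vanishes unless $|l|\leq|\xi_1|/4$, and then $|\xi_2|\simeq|\xi_1|$. If $|\xi_1|\leq K\mu^\nu$, the claim follows, with a larger $\nu$, from $|c|\lesssim|\xi_1|^{2s+\nu}$.

Otherwise the symbol estimates apply. The terms with $j\geq3$ are $O(\beta_l\mu^\nu|\xi_1|^{2s})$. In the terms $j=1,2$ the cutoffs equal $1$. Let $\xi=(\xi_1-\xi_2)/2$ and $c_\pm=c^{\sigma_1\sigma_2}(\xi\pm l/2;J_3,\ldots,J_n)$. The sum of these two terms is
\begin{equation*}
(c_+-c_-)\big(V_l\cdot\xi_1+\sigma_1\gamma_l(\xi_1)\big)+c_-V_l\cdot(\xi_1+\xi_2)+c_-\big(\sigma_1\gamma_l(\xi_1)+\sigma_2\gamma_l(-\xi_2)\big),
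\end{equation*}
where we used that $\gamma_l$ is even. We have $|c_+-c_-|\lesssim\mu^\nu|\xi_1|^{2s-1}$ and $|\xi_1+\xi_2|\lesssim\mu$, so the first two summands satisfy \eqref{claim}. For the third one, we use $|c_-|\lesssim\mu^\nu|\xi_1|^{2s-1/2}$ if $\sigma_1=\sigma_2$, and the mean value theorem for $\gamma_l$ if $\sigma_1=-\sigma_2$. This proves \eqref{claim}.

By the Cauchy-Schwarz inequality in $\xi_1$, the series \eqref{dp} is dominated by a series whose sum is
\begin{equation*}
\lesssim\Big(\sum_l\langle l\rangle^\nu\beta_l\Big)\Big(\sum_J|\xi|^\nu|z_J|\Big)^{n-2}\|z\|_s^2\lesssim\|z\|_s^{n+1}.
\end{equation*}
The kernel of $\cC^M$ is $c(\bJ)\prod_j\chi(|\xi_j|/M)$. It is regular and diagonal uniformly in $M$, so \eqref{claim} holds uniformly as well. Dominated convergence gives the last assertion. Each $\mathcal{D}_{\cC^M}$ is holomorphic, and hence so is their bounded pointwise limit.
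\qed

\medskip

\noindent\textbf{Proof of Theorem \ref{t2}.}~
First let $\theta=|\xi|^{2s}$, $\cC_2=N_\theta$ and $\mathcal{E}=\cC_2+\cC_3+\cC_4$. Only finitely many exponents $\nu$ are involved, and none depends on $s$. We may thus choose $s_*=s_*(d,\tau)$ so that, for $s\geq s_*$, Lemma \ref{bound} applies to $\cC_2,\cC_3,\cC_4$, and these forms as well as $F_3,F_4$ are bounded on $(H_0^s)^2$ by \eqref{tame}. Then
\begin{equation*}
\Psi(z)=\sum_{n=2}^4\Big(\mathcal{D}_{\cC_n}(z)+d\cC_n(z)[R(z)]\Big)-F_3(z)-F_4(z)
\end{equation*}
is analytic on $(H_0^s)^2$.

The function $\mathcal{E}(\chi(|D|/M)z)$ is a polynomial in finitely many modes, so we can differentiate it along the solution. The cutoff commutes with $L$, and $d\cC_2[L]=0$. Using \eqref{h3}-\eqref{h4} and letting $M\to\infty$ by Lemma \ref{bound}, we obtain
\begin{equation}\label{id}
\mathcal{E}(z(t))-\mathcal{E}(z(0))=\int_0^t\Psi(z(t'))dt'.
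\end{equation}

If $z$ has finite support, then $\mathcal{D}_{\cC_n}(z)+d\cC_n(z)[R(z)]=d\cC_n(z)[X(z)-Lz]$. For such a $z$ and small $\alpha\in\mathbb{C}$,
\begin{equation*}
\begin{aligned}
\Psi(\alpha z)={}&\alpha^3\big(d\cC_2[X_2]-F_3\big)(z)\\
&+\alpha^4\big(d\cC_2[X_3]+d\cC_3[X_2]-F_4\big)(z)+O(\alpha^5).
\end{aligned}
\end{equation*}
Both brackets are zero by the definition of $F_3$ and $F_4$. Since $\Psi$ is bounded on a fixed ball, the Schwarz lemma gives
\begin{equation}\label{five}
|\Psi(z)|\lesssim\|z\|_s^5.
\end{equation}
By density this holds for all small $z$. As $|\cC_3(z)|+|\cC_4(z)|\lesssim\|z\|_s^3$, the estimate \eqref{quintic} follows from \eqref{id} and \eqref{five}.

Now let $\nu_*=m_0+\tau/2+1$, increase $s_*$ so that $s_*\geq\nu_*$, and suppose that $|\theta(\xi)|\leq|\xi|^{2(s-\nu_*)}$. By Proposition \ref{hom} i), the kernels of $N_\theta,\cC_3,\cC_4$ are $O(|\bJ|^{2s-2})$, uniformly in $\theta$. So $\mathcal{E}$ is a bounded polynomial on $(H_0^{s-1})^2$, and $\frac{d}{dt}\mathcal{E}(z)=d\mathcal{E}(z)[X(z)]$. The map $X$ is analytic from $(H_0^s)^2$ to $(H_0^{s-1})^2$. Thus the right-hand side is analytic on $(H_0^s)^2$, with a radius and a bound independent of $\theta$. By \eqref{h3}-\eqref{h4} it vanishes to order five, and we conclude as before.
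\qed

\end{document}
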